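\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}
\usepackage[toc,page]{appendix}
\numberwithin{equation}{section}

\newtheorem{conj}{Conjecture}
\newtheorem{dfi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}

\newcommand{\la}{\lambda}\newcommand{\La}{\Lambda}\newcommand{\tht}{\theta}
\newcommand{\ga}{\gamma}\newcommand{\Ga}{\Gamma}\newcommand{\pt}{\partial}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\zb}{\bar z}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newenvironment{pf}{\par\noindent{\bf Proof:} }{$\quad\Box$\par\medskip}

\begin{document}

\title{\bf Natural systems on the Riemannian two-torus\\ with integrals of any degree}
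\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all natural Hamiltonian systems on the two-torus, with a smooth Riemannian metric and a non-constant smooth potential, that have a non-trivial integral polynomial in the momenta. The variables always separate, and every polynomial integral is a polynomial in the Hamiltonian and one integral of degree one or two.

This proves, in all degrees, Conjectures 3.3 and 3.4 of the problem list of Bolsinov, Matveev, Miranda and Tabachnikov.

The proof expands the integral in powers of the Hamiltonian, as does Valent's treatment of surfaces of revolution, and arrives at a linear superposition formula whose poles do not depend on the energy.
\end{abstract}

\noindent MSC 2020 numbers: 37J35, 37J30, 70H06, 53D25.

\tableofcontents

\section{Introduction}

On the sphere, the tops of Goryachev--Chaplygin and of Kovalevskaya give natural systems $H=K+V$ whose extra integral has degree three or four in the momenta. Nothing of this kind has been found on the torus, and the survey \cite{BMMT} records the following expectation as its Conjecture 3.3.

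\begin{conj}\label{conj}
Consider a natural system on $\TT^2$ with a non-constant potential. A polynomial integral of odd degree can exist only together with a linear integral, and a non-trivial one of even degree only together with a non-trivial quadratic integral.
\end{conj}

The special case of a flat metric is Conjecture 3.4 of \cite{BMMT}, communicated by Bialy, and it has been studied since the 1980s. It is known when the potential is a trigonometric polynomial, by work of Kozlov, Treshchev and Denisova \cite{KT,KD}. It is known in degrees three and four, by work of Bialy \cite{Bi1}, Denisova, Kozlov and Treshchev \cite{DK,DKT}, and Agapov and Aleksandrov \cite{AA}. Mironov \cite{Mi} proved it in degree five for analytic potentials. We know of no result for general potentials in degree six or more. For a curved metric, \cite{BMMT} lists even the degrees three and four as open.

In this article we prove Conjecture \ref{conj} for every smooth metric, every non-constant smooth potential and every degree. We also find the whole algebra of polynomial integrals (Theorems \ref{th1} and \ref{th2}).

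Our proof resembles the method by which Valent \cite{Va} handled integrals of arbitrary degree on surfaces of revolution. He expands the integral in powers of the Hamiltonian. The coefficients then obey a triangular recursion, and the solution is a linear superposition with one term for each root of a single polynomial. In his setting these roots are constants chosen in advance. A similar structure appears here without any symmetry. The roots are now the critical points of the integral on a complexified fibre of the energy surface, so they may move with the position and with the energy. The main point of the proof is that the roots which contribute to the superposition do \emph{not} move with the energy. We can therefore examine them at the lowest energy available at a given point, where the particle is at rest.

Several other ingredients have a history. The constancy of the leading coefficient goes back to Birkhoff and Kolokoltsov \cite{Ko}. Bialy and Mironov \cite{BM1,BM2} used critical values on the fibres as Riemann invariants and level sets as a source of closed forms; in degrees three and four they also showed that non-real Riemann invariants are constant. Bialy \cite{Bi2} studied the projections of Liouville tori to $\TT^2$. Our superposition formula is a Loewner equation of the type used by Gibbons and Tsarev \cite{GT}. We prove everything that we need from these sources.

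The article has two Parts.

Part I concerns an integral of even degree. It establishes the superposition formula and the local structure of the system at the points where $dV\neq0$.

Part II uses periods of closed forms to pass to the whole torus, including the regions where $V$ is constant, and then treats the odd degrees. A Conclusion and a short Appendix follow.

\part{The local structure of an even integral}

By uniformization we may take $\TT^2=\CC/L$, where $L$ is a lattice, and
\begin{equation}\label{ham}
H=\frac{p_1^2+p_2^2}{2\La(x)}+V(x),\qquad \La>0,\qquad z=x_1+ix_2 .
\end{equation}
We are free to rotate the coordinates $(x_1,x_2)$. The functions $\La$ and $V$ are $C^\infty$, and $V$ is not constant. An \emph{integral} is a polynomial $F$ in the momenta, with real $C^\infty$ coefficients, such that $\{H,F\}=0$. It is \emph{trivial} if it is a polynomial in $H$. The even and odd parts of an integral are again integrals. Until Section \ref{sodd}, $F$ denotes a non-trivial even integral.

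\section{The expansion in powers of the Hamiltonian}

We use the notations
\[
\xi=p_1+ip_2,\qquad \eta=p_1-ip_2,\qquad s=\xi^2,\qquad \la(x,E)=2\La(x)\,(E-V(x)).
\]
On the level $H=E$ we have $\xi\eta=\la$. Eliminating this product from every monomial gives
\begin{equation}\label{exp}
F=F_0+\sum_{k=1}^N\Big(F_k\,s^k+\bar F_k\,(\la^2/s)^k\Big),\qquad F_N\not\equiv0 .
\end{equation}
The $F_k(x,E)$ are polynomials in $E$, the bar conjugates their coefficients, and $F_0$ is real. From now on $F$ is viewed as a function of $(x,s)$ depending on the parameter $E$. The relation $\{H,F\}=0$ becomes
\begin{equation}\label{X}
\xi\,F_z+\frac{\la}{\xi}\,F_{\zb}+\la_{\zb}\,F_\xi=0 .
\end{equation}
This holds for real momenta when $E>\max V$, hence identically in $\xi$ and $E$.

\begin{prop}\label{top}
The leading coefficient $F_N=f(E)$ does not depend on $x$, and $N\geq1$.
\end{prop}

\begin{pf}
The highest power of $\xi$ in (\ref{X}) gives $\pt_zF_N=0$, so $F_N$ is constant on the torus. If $N=0$ this says that $F$ is trivial.
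\end{pf}

At a fixed point $x$ consider the two rational functions of $s$ and $E$
\begin{equation}\label{U}
U=\frac{F_z}{sF_s},\qquad \widetilde U=\frac{F_{\zb}}{sF_s}.
\end{equation}
The degree of $F$ in $E$ is arbitrary, but it has no influence on them:

\begin{prop}[Triangular recursion]\label{rec}
At $s=\infty$ one has $U=\sum_{k\geq1}U_k\,s^{-k}$, where $U_k$ is a polynomial in $E$ of degree at most $k$. The same holds for $\widetilde U$.
\end{prop}

\begin{pf}
The formal series
\[
G=(F/f)^{1/N}=s+\sum_{k\geq0}g_k\,s^{-k}
\]
has coefficients that are smooth in $x$ and rational in $E$. It satisfies (\ref{X}), and it may replace $F$ in (\ref{U}). These properties survive the substitution $G\to G+c(E)\,G^{-k}$, which adds $c(E)$ to $g_k$ and leaves the earlier coefficients unchanged. Doing this for $k=0,1,\ldots$ we arrange that every $g_k$ has zero mean on $\TT^2$. With $g_{-1}=1$, equation (\ref{X}) reads
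\begin{equation}\label{tri}
\pt_zg_k=-\la\,\pt_{\zb}\,g_{k-1}+2(k-1)\,\la_{\zb}\,g_{k-1},\qquad k\geq0 .
\end{equation}
Suppose that $g_{k-1}$ is a polynomial in $E$ of degree at most $k$. Since $\la$ is affine in $E$, the function $\pt_E^{k+2}g_k$ is annihilated by $\pt_z$. It has zero mean, so it vanishes. Hence $\deg_Eg_k\leq k+1$ for all $k$. It remains to expand
\[
U=\frac{\sum_{k\geq0}(\pt_zg_k)\,s^{-k-1}}{1-\sum_{k\geq0}k\,g_k\,s^{-k-1}},
\]
and likewise $\widetilde U$.
\end{pf}

\noindent{\bf Remark:} The system (\ref{tri}) is a two-variable counterpart of the recursion $\dot\beta_{k+1}=-a\dot\beta_k-\frac12\beta_k+\sigma_k\dot x$ of \cite{Va}, with $\la$ in the role of $a$. There the recursion stops. Here its generating function is rational, and we must locate the poles.

\section{The critical points of the integral}

\begin{dfi}
A \emph{critical point} at the energy $E$ is a pair $(x,s)$ with $s\neq0$ and $F_s=0$. It is \emph{active} if the differential $dF$ with respect to $x$ does not vanish there, and \emph{inactive} otherwise.
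\end{dfi}

At a critical point, $dF$ does not depend on the coordinate used in the fibre.

\begin{prop}\label{circle}
Let $E$ be real with $f(E)\neq0$, and let $\la(x,E)\neq0$. Then every active critical point over $x$, and every pole of $U$ or $\widetilde U$, lies on the circle $|s|=|\la|$.
\end{prop}

\begin{pf}
Since $F(x,\la^2/\bar s)=\overline{F(x,s)}$, for the first claim it suffices to exclude active critical points from the open set
\[
M=\{(x,s)\in\TT^2\times\CC:\ |s|>|\la(x,E)|\}.
\]
Consider the map $\Phi=(F,F_s):M\to\CC^2$. By (\ref{exp}), $F$ extends continuously to the closure of $M$ and is real on its boundary; this includes the points where $\la=s=0$. Moreover $F\sim f s^N$ uniformly as $s\to\infty$. So $\Phi$ is proper over each of the two domains $\{\pm\Im c>0\}\times\CC$. The critical values are bounded, so $(c,0)$ has no preimage for large $|c|$. Both degrees of $\Phi$ are therefore zero.

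Let $(x_0,s_0)\in M$ be an active critical point with value $c_0$. There (\ref{X}) gives $sF_z+\la F_{\zb}=0$, so $|F_z|<|F_{\zb}|$. Thus $dF$ is an orientation-reversing isomorphism $\RR^2\to\CC$. Write $F(x_0,s)-c_0=a(s-s_0)^k+\ldots$ with $a\neq0$ and $k\geq2$. For $x=x_0+\epsilon^kX$ and $s=s_0+\epsilon S$ we have
\[
\big(\epsilon^{-k}(F-c_0),\ \epsilon^{1-k}F_s\big)\ \longrightarrow\ \big(dF(X)+aS^k,\ kaS^{k-1}\big)\qquad(\epsilon\to0),
\]
uniformly on bounded sets. The limit vanishes only at the origin. So $(x_0,s_0)$ is an isolated solution of $\Phi=(c_0,0)$, of local degree $-(k-1)<0$.

It follows that $\Phi$ takes the value $(c,0)$ for all $c$ near $c_0$. By Sard's theorem we can choose such a $c$ that is non-real and is a regular value of $F:M\to\CC$. All preimages of $(c,0)$ are then active, so each has negative local degree. This contradicts the vanishing of the total degree.

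The claim about poles follows from Lemma \ref{div} in the Appendix, since $U$ and $\widetilde U$ are finite at $s=0$ by (\ref{exp}).
\end{pf}

We call an energy \emph{admissible} if $E>\max V$ and $f(E)\neq0$. For $E>\max V$ put
\[
u=\tfrac12\log\la,\qquad \xi=e^{u+i\tht},\qquad v=(\cos\tht,\sin\tht),\qquad n=(-\sin\tht,\cos\tht).
\]
Vectors and covectors are identified by the Euclidean metric. Now $F(x,\tht)$ is a real, $\pi$-periodic trigonometric polynomial of degree $2N$ in $\tht\in\CC/2\pi\ZZ$, and it is polynomial in $E$. By Proposition \ref{circle}, active critical points have real $\tht$. Taking derivatives in $x$ at fixed $\tht$, equation (\ref{X}) becomes
\begin{equation}\label{Xr}
\pt_vF+(\pt_nu)\,F_\tht=0 .
\end{equation}
At a critical point, this equation and its derivative in $\tht$ give
\begin{equation}\label{crit}
\pt_vF=0,\qquad \pt_nF+\pt_vF_\tht+(\pt_nu)\,F_{\tht\tht}=0 .
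\end{equation}

\begin{prop}\label{simple}
At an admissible energy, $F_{\tht\tht}\neq0$ at every active critical point.
\end{prop}

\begin{pf}
Otherwise (\ref{crit}) gives $b:=\pt_vF_\tht=-\pt_nF\neq0$ at the point $(x,\tht)$. Then
\[
F_\tht(x+\tau v,\tht+\sigma)=a\sigma^k+b\tau+O\big(|\sigma|^{k+1}+|\tau\sigma|+\tau^2\big),
\]
with $a\neq0$ real and $k\geq2$. For small $\tau$ of a suitable sign this function has a small non-real zero $\sigma$. The corresponding critical point is active by continuity, which contradicts Proposition \ref{circle}.
\end{pf}

The next result is the heart of the matter.

\begin{prop}[Frozen roots]\label{frozen}
If $(x,\tht)$ is an active critical point at one admissible energy, then $F_\tht(x,\tht)=0$ for every $E$.
\end{prop}

\begin{pf}
Fix $x$, and let
\[
D=s^d+q_1(E)\,s^{d-1}+\cdots+q_d(E)
\]
be the least common denominator of $U$ and $\widetilde U$ in $\CC(E)[s]$. For all but finitely many $E$, its roots are exactly the poles of $U$ and $\widetilde U$.

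Choose a circle $|E|=R$ on which $f$ has no zero. On this circle $U$ is uniformly bounded for $|s|\geq S$, if $S$ is large, so that $|U_k(E)|\leq CS^k$. By Proposition \ref{rec} and the maximum principle,
\[
|U_k(E)|\leq C\,S^k\max(1,|E|/R)^k\qquad\mbox{for all }E\in\CC ,
\]
and the same is true for $\widetilde U$. Hence the roots of $D$ have modulus at most $S\max(1,|E|/R)$. The rational function $q_k$ is therefore a polynomial of degree at most $k$.

For all but finitely many real $E$, Proposition \ref{circle} shows that the roots of $D$ have modulus $2\La\,|E-V(x)|$. So $q_k$ vanishes to order $k$ at $E=V(x)$, and it is a constant multiple of $\la^k$. In other words
\begin{equation}\label{D}
D=\prod_{j=1}^d\,(s-\la\,t_j),\qquad |t_j|=1,\qquad t_j\ \mbox{independent of }E .
\end{equation}

By Proposition \ref{rec}, the polynomials $DU$ and $D\widetilde U$ in $s$ have coefficients in $\CC[E]$. So at every admissible energy the poles of $U$ and $\widetilde U$ are among the $\la t_j$. An active critical point is such a pole, whence $e^{2i\tht}=t_j$ for some $j$. Finally $D$ divides $s^{N+1}F_s$ in $\CC(E)[s]$, which gives $F_\tht(x,\tht)=0$ for all $E$.
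\end{pf}

\section{The superposition formula}

\begin{dfi}
An \emph{active ray} is a pair $(x,\tht)$, with $\tht$ real, that is an active critical point at some admissible energy. We denote the set of active rays by $\cA$, and we call $\tht$ modulo $\pi$ an \emph{active direction} at $x$.
\end{dfi}

By Proposition \ref{frozen} an active ray is critical at all energies. Since $dF$ is polynomial in $E$, it is active at all but finitely many of them. By Propositions \ref{simple} and \ref{frozen}, $\cA$ is locally the graph of a smooth function $\tht(x)$. The vector $v$ therefore lifts to a smooth vector field on $\cA$, whose integral curves we call \emph{characteristics}. They do not depend on the energy.

Let $\kappa=\pt_v\tht(x)$ be the Euclidean curvature of the characteristics, and define on $\cA$
\begin{equation}\label{m}
m=\kappa\,\la-\tfrac12\,\pt_n\la .
\end{equation}
This is an affine function of $E$. Differentiating $F_\tht(x,\tht(x))=0$ gives $\pt_vF_\tht=-\kappa F_{\tht\tht}$, so (\ref{crit}) becomes
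\begin{equation}\label{res}
dF=\frac m\la\,F_{\tht\tht}\;n\qquad\mbox{on }\cA .
\end{equation}
In particular $m$ does not vanish identically in $E$ on any active ray.

The number of active directions is bounded and lower semicontinuous in $x$. So it is locally constant on an open dense set $T^\circ\subset\TT^2$. Near a point of $T^\circ$ the active directions are smooth functions $\tht_1,\ldots,\tht_J$, and we write $n_j,\kappa_j,m_j$ for the associated quantities.

\begin{prop}[Superposition]\label{super}
On $T^\circ$, for all $E>\max V$,
\begin{equation}\label{sup}
dF=F_\tht\sum_{j=1}^J\frac{m_j}{\la}\,\cot(\tht-\tht_j)\;n_j,
\qquad\qquad d\la=-2\sum_{j=1}^Jm_j\,n_j .
\end{equation}
\end{prop}

\begin{pf}
Fix $x\in T^\circ$ and an admissible energy at which all the $\tht_j(x)$ are active. The $1$-form $w=dF/F_\tht$ is rational in $e^{2i\tht}$. By Lemma \ref{div} its only poles are the $\tht_j$. They are simple, with residues $m_jn_j/\la$ by (\ref{res}). By Proposition \ref{top}, $w\to\mp i\,du$ as $\Im\tht\to\mp\infty$, while $\cot(\tht-\tht_j)\to\pm i$. Hence
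\[
w=w_0+\sum_j\frac{m_j}\la\cot(\tht-\tht_j)\,n_j ,
\]
and the two limits give $w_0=0$ and $\sum_jm_jn_j=-\la\,du$. This proves (\ref{sup}) for all but finitely many admissible energies. After multiplying the first relation by $\la$, both are polynomial in $E$.
\end{pf}

Since $V$ is not constant, the second relation in (\ref{sup}) shows that $\cA$ is not empty.

\section{The structure where the potential varies}

We begin with an elementary criterion for separation.

\begin{lem}\label{mirror}
Suppose that, at an admissible energy, $F(x,-\tht)=F(x,\tht)$ for all $x$ in an open set. Then $f(E)$ is real, and $\pt_1\pt_2\la=0$ on that set.
\end{lem}

\begin{pf}
An even, $\pi$-periodic trigonometric polynomial is a polynomial in $\sigma=p_1^2=\la\cos^2\tht$. So $F=P(x,\sigma)=\sum_{k\leq N}b_k(x)\,\sigma^k$, where $b_N=4^Nf(E)$ is a real non-zero constant. The conservation of $F$ reads
\[
p_1\,(\pt_1P+\pt_1\la\;\pt_\sigma P)+p_2\,\pt_2P=0 .
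\]
The two terms have opposite parities in $\tht$, so each of them vanishes. The coefficients of $\sigma^{N-1}$ give $\pt_1b_{N-1}=-Nb_N\,\pt_1\la$ and $\pt_2b_{N-1}=0$.
\end{pf}

\begin{prop}\label{local}
There is an open dense subset $\Omega$ of $\{dV\neq0\}$ such that, near each point of $\Omega$, one of the following holds for all $E$:
\begin{itemize}
\item[(a)] there is exactly one active direction, and $d\la=-2m\,n$;
\item[(b)] there are exactly two active directions, which are constant and perpendicular; taking them as axes, $F(x,-\tht)=F(x,\tht)$ and $\pt_1\pt_2\la=0$.
\end{itemize}
\end{prop}

\begin{pf}
Decompose $F=\sum_kF^{(2k)}$ into parts homogeneous in the momenta, and put $K=H-V$. Call $F^{(2k)}$ \emph{radial} at $x$ if it is a multiple $\beta_kK^k$ there. Since $f\not\equiv0$, at every $x$ some part is not radial. The least degree $2l$ of such a part is upper semicontinuous in $x$. Let $\Omega$ be the set of points of $T^\circ\cap\{dV\neq0\}$ near which $l$ is constant.

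An active direction is critical at all energies, so it is critical for each homogeneous part separately. We claim that $F^{(2l)}$, restricted to a circle of momenta, has exactly two critical directions, and that they are perpendicular. For $l=1$ they are the principal axes of a non-radial quadratic form. Let $l\geq2$. For $k<l$, the terms of degree $2k+1$ in $\{H,F\}=0$ give
\begin{equation}\label{low}
\nabla V\cdot\pt_pF^{(2k+2)}=\La^{-1}K^k\;\nabla\beta_k\cdot p .
\end{equation}
For $k=l-2$ this says $d\beta_{l-2}=(l-1)\,\beta_{l-1}\,dV$. Taking the exterior derivative, we get $d\beta_{l-1}=\beta\,dV$ for some function $\beta$. Then (\ref{low}) for $k=l-1$ shows that $F^{(2l)}-\beta K^l/l$ is annihilated by $\nabla V\cdot\pt_p$. So it is a non-zero multiple of $(p_1\pt_2V-p_2\pt_1V)^{2l}$, whose critical directions are those of $\nabla V$ and of its perpendicular. The claim is proved.

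Thus $J\leq2$ on $\Omega$. The case $J=0$ would give $d\la=0$ for all $E$, hence $dV=0$. The case $J=1$ is (a), by (\ref{sup}).

Let $J=2$, so that $\tht_2=\tht_1+\pi/2$. Pairing the second relation in (\ref{sup}) with $n_j$ and comparing with (\ref{m}), we find $\kappa_1=\kappa_2=0$. So $\tht_1$ is constant along two independent directions, and we may take $\tht_1=0$. The sum in the first relation in (\ref{sup}) is then odd in $\tht$. Hence $\check F(x,\tht)=F(x,-\tht)$ satisfies the same relation as $F$, and their total differentials in $(x,\tht)$ are proportional.

Fix $x$ and an admissible energy at which $(x,0)$ is active. Near this point $F$ is a submersion and $\check F$ is a function of $F$. Every nearby level of $F$ meets $\{\tht=0\}$, where $\check F=F$. So $\check F=F$ near $(x,0)$, and then for all $\tht$ and all $E$ because the identity is polynomial. Lemma \ref{mirror} completes (b).
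\end{pf}

For an active ray let $\cE\in\RR\cup\{\infty\}$ be the zero of the affine function $E\mapsto m$. This defines a smooth map from $\cA$ to the projective line.

\begin{prop}\label{transport}
The function $\cE$ is constant along characteristics. Over an open set where $V$ is constant, $\cE=V$.
\end{prop}

\begin{pf}
Where $V$ is locally constant, (\ref{m}) gives $m=(E-V)(2\kappa\La-\pt_n\La)$, so $\cE=V$. By density it remains to show that $\pt_v\cE=0$ over $\Omega$.

In case (a) take $E_1\neq E_2$ with $m(E_2)\neq0$, and put $\varphi=m(E_1)/m(E_2)$. Then $d\la(E_1)=\varphi\,d\la(E_2)$, so $d\varphi\wedge n=0$, that is $\pt_v\varphi=0$. The ratio $\varphi$ determines $\cE$.

In case (b) we have $m=-\frac12\pt_n\la$, and $\pt_vm=0$ because $\pt_1\pt_2\la=0$.
\end{pf}

\noindent{\bf Remarks:}
\begin{enumerate}
\item Although its conclusion is local, Proposition \ref{local} depends on the compactness of the torus, which entered through Propositions \ref{top}, \ref{rec} and \ref{circle}.
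\item It gives no information where $V$ is locally constant. A smooth potential may have such regions, and they are dealt with in Part II.
\end{enumerate}

\part{The global structure}

\section{Sheets, loops and periods}

Fix an admissible energy, and let $B\subset\CC$ be the set of values of $F$ at its inactive critical points. It is compact. By Sard's theorem, applied to $\Re F$ and to $\Im F$, the sets $\Re B$ and $\Im B$ have measure zero. Hence the complement of $B$ in any open rectangle is connected, since one can travel along horizontal and vertical lines that avoid $B$. In particular the domains
\[
\cC_\pm=\{c:\ \pm\Im c>0\}\setminus B
\]
are connected. A real number outside $\Re B$ will be called a \emph{regular level}. Put
\[
Z_c=\{(x,\tht)\in\TT^2\times(\CC/2\pi\ZZ):\ F(x,\tht)=c\}.
\]

For $c\in\cC_\pm$ the set $Z_c$ contains no critical point, because active critical values are real. The same is true for all large $|c|$. In both cases $Z_c$ is a covering of the torus of degree $4N$.

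For large $|c|$ this covering consists of $4N$ graphs, of two kinds:
\begin{equation}\label{asy}
\begin{array}{llll}
\mbox{outer:}\quad&\xi=\zeta+o(1),\quad&\eta=o(1),\quad& f\,\zeta^{2N}=c,\\[1mm]
\mbox{inner:}&\eta=\zeta'+o(1),&\xi=o(1),& \bar f\,\zeta'^{\,2N}=c .
\end{array}
\end{equation}
By connectedness $Z_c$ is a union of $4N$ graphs for every $c\in\cC_\pm$. We call them \emph{sheets}. They depend holomorphically on $c$, possibly with monodromy, and we regard them as germs in $c$. The shift $\tht\to\tht+\pi$ sends a sheet $a$ to a sheet $-a$ of the same kind.

On a sheet $\tht=\tht_a(x)$, equation (\ref{Xr}) gives $\pt_v\tht_a=\pt_nu$. This says precisely that the form
\[
\omega_a=e^u(\cos\tht_a\,dx_1+\sin\tht_a\,dx_2)=\tfrac12(\eta\,dz+\xi\,d\zb)
\]
is closed. For $\ga\in L\setminus\{0\}$ let $k_\ga(a)$ be its period over the class $\ga$. It is holomorphic in $c$, and by (\ref{asy})
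\begin{equation}\label{per}
k_\ga=\tfrac12\,\zeta\,\bar\ga+o(1)\ \ \mbox{(outer sheets)},\qquad
k_\ga=\tfrac12\,\zeta'\ga+o(1)\ \ \mbox{(inner sheets)}.
\end{equation}

\begin{dfi}
Two distinct sheets are \emph{$\ga$-partners} if their periods $k_\ga$ coincide as germs in $c$.
\end{dfi}

\begin{prop}\label{partner}
Of two $\ga$-partners one is outer and the other inner, and after continuation to large $|c|$ they satisfy
\begin{equation}\label{refl}
\zeta'=\zeta\,\bar\ga/\ga .
\end{equation}
A sheet has at most one $\ga$-partner. If one sheet has a $\ga$-partner, then so does every sheet over $\cC_+$ and $\cC_-$.
\end{prop}

\begin{pf}
Being partners is preserved by analytic continuation. The first two statements then follow from (\ref{per}). Continuation around a large circle multiplies $\zeta$ and $\zeta'$ by $e^{i\pi/N}$, so it permutes the outer sheets transitively, and also the inner ones. This gives the last statement.
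\end{pf}

Now let $c_0$ be a regular level. The critical points in $Z_{c_0}$ form a compact set, and all of them are active. By (\ref{res}) they form a regular level set of $F|_{\cA}$, tangent to the characteristic field. So they make up finitely many closed characteristics.

\begin{dfi}
A \emph{loop} is a closed characteristic obtained in this way, at some admissible energy and some regular level. Its \emph{class} is the homology class $\ga\in L$ of its projection to $\TT^2$.
\end{dfi}

Regular levels are open and dense in $\RR$. Hence each loop $\Ga$ belongs to a family $\Ga_c$ of loops of the same class, with $c$ near $c_0$, which fills a neighbourhood of $\Ga$ in $\cA$. Moreover the loops are dense in $\cA$, and loops occur at every admissible energy at which some critical point is active.

\begin{prop}\label{fold}
Let $\Ga$ be a loop of class $\ga$ at the level $c_0$.
\begin{itemize}
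\item[(i)] We have $\ga\neq0$. As $c\to c_0$ in $\cC_+$, or in $\cC_-$, exactly two sheets come together along $\Ga$, and they are $\ga$-partners.
\item[(ii)] If $F(y,2\tht_0-\tht)=F(y,\tht)$ for all $\tht$ and for some ray $(y,\tht_0)$ of $\Ga$, then $\ga$ is parallel to the direction $\tht_0$.
\end{itemize}
\end{prop}

\begin{pf}
The critical points on the family $\Ga_c$ are simple. So, for $c$ in a small half-disc centred at $c_0$ and contained in $\cC_\pm$, the equation $F=c$ has exactly two roots close to each of them. By connectedness these roots belong to two fixed sheets $a$ and $b$.

Let $c_1$ be real and close to $c_0$, and compute the periods along the projection of $\Ga_{c_1}$. As $c\to c_1$, both $\omega_a$ and $\omega_b$ tend along this curve to $e^uv$, where $v$ is its unit tangent. Therefore
\[
\oint\omega_a,\ \oint\omega_b\ \longrightarrow\ \oint e^u\,|dx|>0 .
\]
The forms are closed, so $\ga\neq0$. The holomorphic function $k_\ga(a)-k_\ga(b)$ tends to zero at every point of a real interval, so it vanishes identically. This proves (i).

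In the situation of (ii) we have $\tht_b(y)=2\tht_0-\tht_a(y)$ for $c$ near $c_0$, and this persists under continuation. Taking $a$ to be the outer sheet, we get $\zeta'=e^{-2i\tht_0}\zeta$. Now compare with (\ref{refl}).
\end{pf}

\section{Separation of the variables}

We say that two loops are \emph{compatible} if their classes, viewed as vectors of $\CC$, are parallel or perpendicular. This is an equivalence relation.

\begin{prop}\label{cross}
The projections of two incompatible loops intersect, and $V$ is constant near each point of intersection.
\end{prop}

\begin{pf}
The classes are non-zero and not parallel, so the projections meet at some point $y$. The two directions at $y$ differ modulo $\pi$. Otherwise the loops, being characteristics, would coincide up to reversal. Through every point $y'$ near $y$ there pass two loops of the same two classes, again with different directions.

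If $V$ is not constant near $y$, we can take $y'\in\Omega$, and case (b) of Proposition \ref{local} applies there. The two directions are perpendicular, and $F(y',\cdot)$ is symmetric about each of them. By Proposition \ref{fold}(ii) the classes are perpendicular, a contradiction.
\end{pf}

\begin{prop}\label{compat}
Any two loops are compatible.
\end{prop}

\begin{pf}
Suppose that $\Ga_1$ and $\Ga_2$ are incompatible, and let $V_0$ be the value of $V$ at a point $y$ where they cross. By Propositions \ref{cross} and \ref{transport}, $\cE=V_0$ on both loops. Any other loop is incompatible with one of them, so by the same two Propositions $\cE=V_0$ on it as well. By density $\cE=V_0$ on all of $\cA$.

The second relation in (\ref{sup}) is affine in $E$, so we may evaluate it at $E=V_0$. It shows that $\La\,(V_0-V)$ is constant on the torus. This function vanishes at $y$. Hence $V$ is constant, which we have excluded.
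\end{pf}

We now rotate the coordinates so that the class of every loop is real or purely imaginary.

\begin{prop}\label{symm}
We have $F(x,-\tht)=F(x,\tht)$ for all $x$, $\tht$ and $E$.
\end{prop}

\begin{pf}
It suffices to treat an admissible energy at which there is a loop, since all but finitely many admissible energies have this property. Let $\ga$ be the class of such a loop. By Propositions \ref{partner} and \ref{fold} every sheet $a$ has a $\ga$-partner $a^*$, and $(-a)^*=-a^*$. We call the four distinct sheets $\pm a,\pm a^*$ a \emph{block}. By (\ref{refl}) and Proposition \ref{compat}, the two sheets that come together along any loop are of the form $a,a^*$ or $a,-a^*$.

Fix $x$. If $F(x,\tht)\in\cC_\pm$, let $a$ be the sheet through $(x,\tht)$, and put
\[
\tht^*=\tht_{a^*}(x),\qquad h(\tht)=e^{2i(\tht+\tht^*)} .
\]
The function $h$ is holomorphic where it is defined, and it is bounded when $\Im\tht$ is bounded. By (\ref{asy}) and (\ref{refl}), with $\bar\ga/\ga=\pm1$, it tends to $1$ as $\Im\tht\to\pm\infty$. We shall show that $h$ extends holomorphically to $\CC/2\pi\ZZ$. Then $h=1$, so that $\tht^*=-\tht$ modulo $\pi$, and $F(x,\tht)=F(x,\tht^*)=F(x,-\tht)$.

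\emph{First step: crossing a regular level.} Let $c_0=F(x,\tht_0)$ be a regular level that is not a critical value of $F(x,\cdot)$. We claim that $\tht^*$ has the same limit at $\tht_0$, modulo $\pi$, from $\cC_+$ and from $\cC_-$.

As $c\to c_0$ from one side, every sheet converges to a continuous graph in $Z_{c_0}$, by continuity of the roots. These limits cover $Z_{c_0}$, and two of them meet only along a loop. So each connected component of $Z_{c_0}$ is a union of limits of sheets from a single block. If a component $Z$ contains a loop, then $Z\cup(-Z)$ is the limit of the whole block. Let $Z$ be the component containing $(x,\tht_0)$.

Suppose that $Z$ contains a loop. Then $Z\cup(-Z)$ is the limit of one block from above and of one block from below. Its four points over $x$ are $\tht_0$, $\tht_0+\pi$, and the limits of $\tht^*$ and $\tht^*+\pi$, from either side. The claim follows.

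Suppose that $Z$ contains no loop. Then it is the limit from above of a single sheet $a$. The component containing the limit of $a^*$ has no loop either. Otherwise this component and its opposite would exhaust the limit of the block, and one of them would be $Z$. So both $a$ and $a^*$ continue holomorphically across $c_0$. Their periods $k_\ga$ remain equal, so they are still partners over $\cC_-$. The claim follows again.

\emph{Second step: the extension.} Let $c_1=F(x,\tht_1)$ be any complex number that is not a critical value of $F(x,\cdot)$. On a small square around $c_1$ all roots of $F(x,\cdot)=c$ are holomorphic functions of $c$, and $c$ is a coordinate near $\tht_1$. The intersection of this square with $\cC_+$ is connected, so on it $\tht^*$ is one of these roots. The same holds for $\cC_-$. If $c_1$ is not real, this gives the extension near $\tht_1$. If $c_1$ is real, the two roots agree modulo $\pi$ at all regular levels in the square, by the first step, hence identically. Only finitely many points remain, and they are removable because $h$ is locally bounded.
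\end{pf}

We can now collect the results for even integrals.

\begin{thm}\label{th1}
Let the system (\ref{ham}) on $\TT^2$ have a non-constant potential and a non-trivial even integral. Then, after a rotation of the coordinates,
\begin{equation}\label{liou}
H=\frac{\frac12(p_1^2+p_2^2)+W_1(x_1)+W_2(x_2)}{\La_1(x_1)+\La_2(x_2)},
\end{equation}
where the $\La_j$ and $W_j$ are smooth functions on $\TT^2$. The even integrals are exactly the polynomials in $H$ and in the non-trivial quadratic integral
\begin{equation}\label{Q}
Q=p_1^2+2W_1-2\La_1H .
\end{equation}
\end{thm}

\begin{pf}
By Proposition \ref{symm} and Lemma \ref{mirror}, $\pt_1\pt_2\la=0$ for all admissible energies. So $\pt_1\pt_2\La=\pt_1\pt_2(\La V)=0$. The Fourier frequencies of $\La$ and $\La V$ therefore lie on the two axes, which gives (\ref{liou}). Since $V$ is not constant, at least one non-zero frequency occurs. The pair of axes is thus determined by the system and does not depend on $F$.

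Write $\la=\la_1(x_1)+\la_2(x_2)$, with $\la_j=2(E\La_j-W_j)$. On the level $H=E$ we have $Q=p_1^2-\la_1$, which is conserved. Its expansion (\ref{exp}) has $N=1$ and $f=1/4$.

For any non-trivial even integral $F$, the polynomial $f$ has real coefficients by Lemma \ref{mirror}. Hence $F-4^Nf(H)\,Q^N$ is an even integral with a smaller $N$, or zero. Induction on $N$ ends the proof.
\end{pf}

\section{Integrals of odd degree}\label{sodd}

If $F$ is a non-zero odd integral, then $F^2$ is even. It is non-trivial: otherwise the trigonometric polynomial $F(x,\cdot)$ would be constant at each energy, hence zero since it is odd. So Theorem \ref{th1} applies. In (\ref{liou}) we call $x_j$ \emph{cyclic} if $\La_j$ and $W_j$ are both constant. At most one coordinate is cyclic.

\begin{prop}\label{odd}
If neither coordinate is cyclic, the system (\ref{liou}) has no non-zero odd integral. If $x_2$ is cyclic, the integrals are exactly the polynomials in $H$ and $p_2$.
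\end{prop}

\begin{pf}
Let $F$ be odd and suppose that neither coordinate is cyclic. By Theorem \ref{th1}, $F^2=\Psi(H,Q)$ for a polynomial $\Psi$. If $F\neq0$, we can choose $E>\max V$ such that $\Psi(E,\cdot)\neq0$ and neither $\la_1$ nor $\la_2$ is constant.

As a function of the complex angle $\tht$, the integral $Q=\la\cos^2\tht-\la_1$ has the two critical values $-\la_1(x_1)$ and $\la_2(x_2)$. Choose $x$ so that neither is a root of $\Psi(E,\cdot)$. Every root is then attained by $Q$ at non-critical points only. The zeros of $F^2$ have even order, so all roots of $\Psi(E,\cdot)$ have even multiplicity. Hence $F(x,\cdot)$ is a non-zero polynomial in $Q$, and it is $\pi$-periodic. This is impossible for an odd $F$.

Now let $x_2$ be cyclic. We may take $\La_2=W_2=0$, so that $p_2$ is an integral and $Q=-p_2^2$. If $F$ is odd then $p_2F$ is even, so $p_2F=\Psi(H,p_2^2)$. Setting $p_2=0$ gives $\Psi(H,0)=0$, and $F$ is a polynomial in $H$ and $p_2$.
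\end{pf}

Theorem \ref{th1} and Proposition \ref{odd} together give the full classification.

\begin{thm}\label{th2}
For a natural system on $\TT^2$ with a smooth Riemannian metric and a non-constant smooth potential, the algebra of integrals polynomial in the momenta is one of the following:
\begin{enumerate}
\item $\RR[H]$;
\item $\RR[H,Q]$, when $H$ has the form (\ref{liou}) with no cyclic coordinate;
\item $\RR[H,p_2]$, when $H$ has the form (\ref{liou}) with $x_2$ cyclic.
\end{enumerate}
In particular Conjecture \ref{conj} is true in every degree. For a flat metric, a non-trivial polynomial integral exists if and only if $V=V_1(x_1)+V_2(x_2)$ in suitable orthonormal coordinates.
\end{thm}

\section{Conclusion}

Once the potential is not constant, integrals of high degree add nothing on the torus to Liouville's separation of variables. The method has limits, which suggest some further questions.
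\begin{enumerate}
\item Constant potentials are not covered. The perpendicularity of the active directions comes from a point where $dV\neq0$, and a geodesic flow has no such point. We make no claim about geodesic flows, nor about integrals that exist on a single energy level.
\item A magnetic term destroys the parity in the momenta and changes the recursion (\ref{tri}). Is there an analogue of Proposition \ref{frozen} for magnetic systems integrable at all energies?
\item On the sphere the leading coefficient has zeros, and the degree count of Proposition \ref{circle} no longer applies as it stands. Can a corrected count restrict the degrees that occur there?
\item We used Sard's theorem for $C^\infty$ maps. The least regularity of $\La$ and $V$ for which Theorem \ref{th2} holds remains to be found.
\end{enumerate}

\begin{appendices}
\section{Inactive critical points give no poles}

\begin{lem}\label{div}
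Let $F(x,s)$ be smooth near $(x_0,s_0)$ and holomorphic in $s$, with $F(x_0,\cdot)$ non-constant. Suppose that all critical points near $(x_0,s_0)$ are inactive. Then at $x=x_0$ the quotient $dF/F_s$ is holomorphic at $s_0$.
\end{lem}

\begin{pf}
Take a small closed disc $\Delta$ around $s_0$ in which $F_s(x_0,\cdot)$ has no zero other than $s_0$. For $x$ near $x_0$, the number of distinct zeros of $F_s(x,\cdot)$ in $\Delta$ is bounded and lower semicontinuous. So it is locally constant on an open dense set. There the zeros $s_j(x)$ have locally constant multiplicities $\mu_j$. They are smooth in $x$, being simple zeros of $\pt_s^{\mu_j}F$.

Since they are inactive, the values $r_j=F(x,s_j(x))$ are locally constant. We can write
\[
F-r_j=(s-s_j(x))^{\mu_j+1}\,G_j(x,s),
\]
with $G_j$ smooth, and holomorphic in $s$. Thus $dF$ vanishes at $s_j$ to order at least $\mu_j$, and $dF/F_s$ has no pole in $\Delta$.

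The integrals
\[
\oint_{\pt\Delta}(s-s_0)^k\,\frac{dF}{F_s}\;ds,\qquad k\geq0,
\]
are continuous in $x$ and vanish on a dense set. So they vanish at $x_0$, which means that the principal part at $s_0$ is zero.
\end{pf}
\end{appendices}

\end{document}
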